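# Fluctuating hydrodynamics from hard sphere dynamics at power-law Knudsen number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the Landau–Lifshitz equations of linear fluctuating hydrodynamics from the deterministic dynamics of $N$ hard spheres, in every dimension $d\ge2$, when the Knudsen number is a small negative power of $N$. Earlier derivations of viscous fluid equations from this dynamics allowed at most a power of $\log\log N$ collisions per particle. The convergence is in law. It holds conditionally on the initial microstate known to a prescribed polynomial accuracy, and it lasts for a prescribed polynomial time. There are two difficulties: (i) after about $\log N$ collisions the history of one particle involves the whole gas; and (ii) the white noise of the limit must be extracted from a dynamics that has none. For (i), we show that polynomially small random kicks do not change the statistics of the gas, and that in the kicked gas collision histories can be stopped at logarithmic size. For (ii), we show that the amplified kicks form an asymptotically Gaussian martingale.

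## 1. Introduction

Hilbert's sixth problem asks for the equations of fluid mechanics as a consequence of Newton's laws. For a dilute gas, the difficulty is measured by the Knudsen number $\mathrm{Kn}$, the ratio of the mean free path to the size of the system. Viscosity and heat conduction act after $\mathrm{Kn}^{-2}$ collisions per particle. To reach a regime $\mathrm{Kn}=N^{-b}$, one must therefore follow each particle through polynomially many collisions.

Lanford's derivation of the Boltzmann equation [Lan75] covers a fraction of one collision time, and so does Spohn's result on fluctuations [Spo81]. Near equilibrium, Bodineau, Gallagher and Saint-Raymond [BGS17] reached diffusive times and obtained the Stokes–Fourier equations. With Simonella they derived the linearized and the fluctuating Boltzmann equations for long times [BGSS23, BGSS24a], and then linear fluctuating hydrodynamics [BGSS24b]. The last work is the closest to ours.

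Far from equilibrium, Deng, Hani and Ma [DHM24, DHM25] derived the Boltzmann equation on its whole regular lifespan, and deduced the Euler and Navier–Stokes equations. Deng, Jiang and Wu [DJW26] and OpenAI [OAI26a] treated short-range potentials, and [OAI26b] treats fluctuations on the regular lifespan.

In all these works the number of collisions per particle is fixed, or is bounded by a power of $\log\log N$. Pulvirenti and Simonella [PS26] discuss the gap between this regime and the hydrodynamic scaling, which has been reached by adding noise to the dynamics [OVY93]. There is also a structural obstacle at $\log N$ collisions. By then the collision history of one particle is expected to contain a positive fraction of the gas, and it is no longer close to a tree.

In this paper we pass this obstacle for hard spheres near equilibrium. We identify the full law of the mass, momentum and energy fields at power-law Knudsen number, including the thermal noise predicted by Landau and Lifshitz [LL57].

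### 1.1. Setup and the main result

**Definition 1.1 (The dynamics and the ensemble).** Fix $d\ge2$ and $0<a\le1$. For small $\varepsilon>0$ put
$$\mu=\varepsilon^{1-d},\qquad L=\varepsilon^{-a},\qquad N=\mu L^d .$$
A particle is a point $z=(x,v)\in(\mathbb R/L\mathbb Z)^d\times\mathbb R^d$. Let $M$ be the standard Gaussian density and $\mathfrak m(dz)=M(v)\,dx\,dv$. The **Gibbs measure** is the Poisson process of intensity $\mu\mathfrak m$, conditioned on all distances exceeding $\varepsilon$. We write $\mathbb E$ for its expectation.

Particles move freely until two of them, $(x,v)$ and $(x+\varepsilon\omega,v_*)$ with $|\omega|=1$, touch with $(v-v_*)\cdot\omega>0$. Their velocities then become
$$v'=v-((v-v_*)\cdot\omega)\omega,\qquad v_*'=v_*+((v-v_*)\cdot\omega)\omega .$$
This flow $X(t)$ is defined almost everywhere and preserves the Gibbs measure [Ale75].

The mean free path is of order one, so $\mathrm{Kn}=1/L=N^{-a/(d-1+ad)}$.

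**Definition 1.2 (Hydrodynamic modes).** On $L^2(M)$ let
$$\mathcal Lu(v)=\iint((v-v_*)\cdot\omega)_+M(v_*)\big[u(v')+u(v_*')-u(v)-u(v_*)\big]\,d\omega\,dv_* .$$
For $p\in\mathbb Z^d\setminus\{0\}$ put $k=2\pi p/L$ and $\hat p=p/|p|$. The kernel of $\mathcal L$ has the following orthonormal basis $(e_\alpha)$, with speeds $c_\alpha$:

- the $d-1$ shear modes $e\cdot v$, where $e$ runs over an orthonormal basis of $p^\perp$, with speed $0$;
- the heat mode $(|v|^2-d-2)/\sqrt{2d+4}$, with speed $0$;
- the two sound modes $\big(|v|^2/\sqrt{d(d+2)}\pm\hat p\cdot v\big)/\sqrt2$, with speeds $\pm\sqrt{(d+2)/d}$.

The currents $j_\alpha=(\hat p\cdot v-c_\alpha)e_\alpha$ are orthogonal to $\ker\mathcal L$. The numbers
$$\kappa_\alpha=\langle j_\alpha,(-\mathcal L)^{-1}j_\alpha\rangle>0$$
are the Chapman–Enskog viscosity, thermal diffusivity and sound damping. On the diffusive time scale $t=L^2\tau$ define
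$$Z_{p,\alpha}(\tau)=\frac{e^{-ic_\alpha|k|t}}{\sqrt N}\sum_{(x,v)\in X(t)}e^{ik\cdot x}e_\alpha(v).$$
We keep one $p$ from each pair $\{p,-p\}$, since the other gives complex conjugates. In these variables the **Landau–Lifshitz equations** are
$$dY_{p,\alpha}=-\lambda_{p,\alpha}Y_{p,\alpha}\,d\tau+\sqrt{2\lambda_{p,\alpha}}\,dW_{p,\alpha},\qquad \lambda_{p,\alpha}=4\pi^2|p|^2\kappa_\alpha. \tag{1.1}$$
Here the $W_{p,\alpha}$ are independent complex Brownian motions with $\mathbb E|W(\tau)|^2=\tau$.

**Theorem 1.3.** *For every $d\ge2$ and $A\ge1$ there is $a_0>0$ such that the following holds for $0<a\le a_0$. Fix a finite set $S$ of modes $(p,\alpha)$ and vectors $w_0,\dots,w_q\in\mathbb C^S$. Let $Y$ solve (1.1) with $Y(0)=Z(0)$ and with noise independent of $X(0)$. Let $F$ be any function of $X(0)$ whose supremum norm and Lipschitz constant in the positions are at most $\varepsilon^{-A}$. Then, for small $\varepsilon$,*
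$$\Big|\mathbb E\Big[Fe^{i\,\mathrm{Re}\sum_jw_j\cdot Z(\tau_j)}\Big]-\mathbb E\Big[Fe^{i\,\mathrm{Re}\sum_jw_j\cdot Y(\tau_j)}\Big]\Big|\le\varepsilon^{a/2}\big(1+\|F\|_{L^2}\big), \tag{1.2}$$
*uniformly in $F$ and in times $0=\tau_0<\dots<\tau_q\le\varepsilon^{-A}$ with $\tau_j-\tau_{j-1}\ge L^{-2}$.*

**Corollary 1.4.** *Let $0<a\le a_0$.*

1. *Under the Gibbs measure, $Z$ converges in finite-dimensional distributions to the stationary solution of (1.1).*
2. *Let the initial law have density $F$ as in Theorem 1.3, with $\|F\|_{L^2}\le\varepsilon^{-a/4}$. Suppose that under this law $Z(0)/b_\varepsilon\to z_0$ in probability, where $b_\varepsilon\to\infty$. Then $Z_{p,\alpha}(\tau)/b_\varepsilon\to e^{-\lambda_{p,\alpha}\tau}(z_0)_{p,\alpha}$ in probability. Thus a perturbation above the thermal level obeys the linearized Navier–Stokes–Fourier equations.*

*Proof.* The variance of $Z(0)$ is bounded by Lemma A.2. With $F=1$ and $\tau_1=|\log\varepsilon|$, (1.2) shows that $Z(\tau_1)$ is asymptotically a standard complex Gaussian vector. By stationarity, $Z(0)$ has the same law up to deterministic phases. Now (1) follows from (1.2). In (2), the theorem shows that $Z(\tau)-e^{-\lambda\tau}Z(0)$ converges in law, so it is $o(b_\varepsilon)$ in probability. ∎

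**Remark 1.5.** The theorem concerns the linear regime, and $a_0$ is small. We do not derive the nonlinear fluid equations at power-law Knudsen number, because our a priori bounds come from the invariant measure. We also do not treat the smooth potentials of [DJW26], because Section 3 uses the dispersing character of hard collisions.

### 1.2. Ideas of the proof

1. **Noise can be added without changing the statistics.** We displace all particles at random by $\varepsilon^{A_2}$ at regular times. The displacements soon change the trajectory completely. Nevertheless, the kicked trajectory stays close to a true trajectory with different initial positions, and this correspondence almost preserves the measure. Statistical stability of this kind is classical for a fixed hyperbolic system [OW91]. We obtain constants polynomial in the number of particles, using only the positivity of Sinai's curvature operator [Sin70].

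2. **Compensated collision histories.** As in [BGS17, BGSS23], we expand an observable backward in time, prune the expansion, and estimate the remainders in $L^2$. We use compensated (Wiener–Itô) sums. Then the squared weights of the histories are probabilities for a branching process, and the main terms suffer no exponential loss.

3. **Finite memory.** We stop a history when it has $c_1|\log\varepsilon|$ particles. Up to a power of $\varepsilon$, it then contains a long chain of scatterings. Such a chain is destroyed by a kick, so the history averages to almost zero. The expansion never needs to reach time zero.

4. **The origin of the white noise.** What remains is a martingale with one increment per kick, as in Gordin's method [Gor69]. Each increment is nearly Gaussian, and stationarity determines the total variance.

### 1.3. Parameters and notations

We put $\ell=|\log\varepsilon|$ and $\delta=\ell^{-5}$. Constants $C,c,c_0$ depend only on $d$, except in Section 3 and in the proof of Theorem 1.3, where $C$ may depend on the data of the statement. Constants $C_*,c_*$ may also depend on the exponent $A_2$.

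The symbol $\lesssim$ hides constants and fixed powers of $\ell$. A quantity is **negligible** if it is smaller than every power of $\varepsilon$. We write $\langle v\rangle=1+|v|$ and
$$\nu(v)=\iint((v-v_*)\cdot\omega)_+M(v_*)\,d\omega\,dv_* ,\qquad c\langle v\rangle\le\nu(v)\le C\langle v\rangle .$$
For a function $h(x,v)$ put
$$\Delta h=h(x,v')+h(x+\varepsilon\omega,v_*')-h(x,v)-h(x+\varepsilon\omega,v_*),$$
$$\mathcal L^\varepsilon h=\iint((v-v_*)\cdot\omega)_+M(v_*)\,\Delta h\,d\omega\,dv_*=-\nu h+Kh .$$
By the symmetries of the collision measure, $\int\mathcal L^\varepsilon h\,d\mathfrak m=0$. For the Mecke formula and Wiener–Itô integrals we refer to [LP17].

## 2. The kicked dynamics and statements of the main estimates

**Definition 2.1 (The kicked dynamics).** A **grid** is a partition of $[0,T]$ with steps in $[\delta/2,\delta]$. Let $\sigma=\varepsilon^{A_2}$. The process $\tilde X$ starts from the Gibbs measure and follows the hard sphere flow between grid times. At each grid time $r>0$, every position is displaced by an independent uniform vector in $[-\sigma,\sigma]^d$. Call the family of displacements $\xi_r$. We put $\tilde X(r)=\tilde X(r-)+\xi_r$, unless this creates an overlap, in which case the whole kick is cancelled.

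Since the kicks are symmetric, $\tilde X(t)$ has the Gibbs law for every $t$. For a function $H$ of the configuration define the martingale increment
$$U_r(H)=H(\tilde X(r-)+\xi_r)-\mathbb E\big[H(\tilde X(r-)+\xi_r)\,\big|\,\tilde X(r-)\big].$$

**Definition 2.2 (Compensated sums and tame kernels).** For a symmetric function $\varphi$ of $n$ particles let
$$I_n(\varphi)(X)=\sum_{S\subset X,\ |S|\le n}\frac{(-\mu)^{n-|S|}}{(n-|S|)!}\int\varphi(S,Z)\,\mathfrak m^{\otimes(n-|S|)}(dZ),$$
$$\|\varphi\|_n^2=\frac{\mu^n}{n!\,N}\int|\varphi|^2\,d\mathfrak m^{\otimes n}.$$
We call $\varphi$ **$b$-tame** if, for every set $Y$ of $j$ particles with $1\le j\le n$,
$$\frac{\mu^{n-j}}{(n-j)!}\int|\varphi(Y,Z)|\prod_{Z}e^{-|v|^2/4}\,dZ\le b\prod_Y\langle v\rangle . \tag{2.1}$$

The theorem follows from three propositions.

**Proposition 2.3 (Statistical stability).** *For every $A_1$, the following holds if $A_2$ is large enough. If $\mu,L,T\le\varepsilon^{-A_1}$, there is a coupling of $X$ and $\tilde X$ such that, with probability at least $1-\varepsilon^{A_1}$, they have the same number of particles and the same initial velocities, and $|X(r)-\tilde X(r)|\le\varepsilon^{A_1}$ at all grid times.*

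The proof is in Section 3. It does not use the relation $\mu=\varepsilon^{1-d}$, so the proposition also holds for dense gases.

**Proposition 2.4 (Gaussian increments).** *There is $c_0\in(0,1)$ with the following property. Let $H=N^{-1/2}\,\mathrm{Re}\sum_{n\le c_0\ell}I_n(\varphi_n)$, where the $\varphi_n$ are $b$-tame and $b\le\varepsilon^{-1/100}$. Put $s^2=\mathbb E\,U_r(H)^2$. Then*
$$\Big\|\mathbb E\big[e^{iU_r(H)}\,\big|\,\tilde X(r-)\big]-e^{-s^2/2}\Big\|_{L^2}\le b\,\varepsilon^{1/10}.$$

The proof is in Section 4.

**Proposition 2.5 (Martingale representation).** *For $A_2\ge100d$ there is $\gamma\in(0,1/200]$, independent of $a\le1$, with the following property. Let $J=[s_0,s_1]$ be a grid interval. On $J$ let $h=e^{ik\cdot x}u(t,v)$, with $k\in\frac{2\pi}L\mathbb Z^d\setminus\{0\}$, satisfy $|h|\le1$ and $|(\partial_t+v\cdot\nabla_x)h|\le\langle v\rangle$. Put*
$$\mathcal Dh=(\partial_t+v\cdot\nabla_x+\mathcal L^\varepsilon)h,\qquad \|\Delta h\|^2=\sup_{t\in J}\int|\Delta h|^2((v-v_*)\cdot\omega)_+M(v)M(v_*)\,d\omega\,dv\,dv_* .$$
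*Then there are functions $G_r=\sum_{2\le n\le c_0\ell}I_n(g_n(r))$, indexed by grid times, with $\varepsilon^{-1/200}$-tame kernels, which vanish unless $s_0-2\ell^2\le r\le s_0$. For every grid time $s\le s_0$ they satisfy*
$$\begin{aligned}&I_1(h(s_1))(\tilde X(s_1-))-I_1(h(s_0))(\tilde X(s_0))-\int_JI_1(\mathcal Dh)(\tilde X(t))\,dt\\&\qquad=G_s(\tilde X(s))+\sum_{r>s}U_r(G_r)+O_{L^2}\big(\varepsilon^\gamma\sqrt N\big),\end{aligned} \tag{2.2}$$
$$\|G_s\|_{L^2}\lesssim\sqrt N\big(\|\Delta h\|+\varepsilon^\gamma\big). \tag{2.3}$$

The proof occupies Sections 5 and 6.

*Proof of Theorem 1.3 assuming Propositions 2.3–2.5.* Take $A_1=2A+10d$, take $A_2\ge10A_1$ as in Proposition 2.3, and put $a_0=\gamma/6$. Choose a grid containing the times $t_j=L^2\tau_j$. By Proposition 2.3 and the bounds on $F$, replacing $X$ by $\tilde X$ changes the first term of (1.2) by $O(\varepsilon)$. From now on $Z$ is computed from $\tilde X$.

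Fix a mode and an interval $[t_{j-1},t_j]$. Let $u$ be the approximate eigenfunction of Lemma A.3. Define $V_0$ by $e^{V_0^2/8}=\varepsilon^{-\gamma/2}$, and put
$$h=e^{ik\cdot x}e^{-ic_\alpha|k|t}\,\theta(t)\,u(v)\mathbb 1_{|v|\le V_0},\qquad \theta(t)=e^{-\kappa_\alpha|k|^2(t_j-t)} .$$
We have $\|\langle v\rangle u\mathbb 1_{|v|>V_0}\|_{L^2(M)}\lesssim\varepsilon^{\gamma/2}$ and $\|\mathcal Lf\|_{L^2(M)}\le C\|\langle v\rangle f\|_{L^2(M)}$. Since $\varepsilon^{\gamma/2}\le L^{-3}$, it follows that
$$|h|\le C\varepsilon^{-\gamma/2}\theta,\qquad \|\mathcal Dh\|_{L^2(M)}\lesssim L^{-3}\theta,\qquad \|\Delta h\|\lesssim L^{-1}.$$

Apply Proposition 2.5, after normalizing $h$, on each grid interval in $[t_{j-1},t_j]$, with $s=t_{j-1}$. Add the results and divide by $\sqrt N$. The sum of $\theta$ over the grid is $\lesssim L^2$. In $L^2$, the following terms are therefore $\lesssim\varepsilon^a$:

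- the errors in (2.2), which add up to $\lesssim L^2\varepsilon^{\gamma/2}$;
- the integral of $I_1(\mathcal Dh)$, and the error made by replacing $u\mathbb 1_{|v|\le V_0}$ by $e_\alpha$ at the two endpoints, both by Lemma A.2;
- the terms $G_s$, by (2.3), since only $\lesssim1$ of them are nonzero;
- the jumps of $I_1(h)$ at the kicks, each of which is at most $C\sigma\|h\|_\infty|\tilde X|$.

Let $E_j$ be the diagonal matrix $e^{-\lambda(\tau_j-\tau_{j-1})}$. For bounded $w\in\mathbb C^S$ we obtain
$$\mathrm{Re}\,w\cdot\big(Z(\tau_j)-E_jZ(\tau_{j-1})\big)=\sum_{t_{j-1}<r<t_j}U_r(H_r)+\mathrm{err},\qquad\|\mathrm{err}\|_{L^2}\lesssim\varepsilon^a . \tag{2.4}$$
Here $H_r$ is as in Proposition 2.4, with constants $b_r\le\varepsilon^{-1/100}$ and $\sum_rb_r\lesssim L^2\varepsilon^{-1/100}$.

The increments in (2.4) are orthogonal to each other and to $Z(\tau_{j-1})$. By stationarity and Lemma A.2, their variances $s_r^2$ satisfy
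$$\Big|\sum_rs_r^2-\tfrac12\big(|w|^2-|E_jw|^2\big)\Big|\lesssim\varepsilon^a .$$
The quantity $\frac12(|w|^2-|E_jw|^2)$ is the variance of $\mathrm{Re}\,w\cdot(Y(\tau_j)-E_jY(\tau_{j-1}))$.

Finally, write $\sum_jw_j\cdot Z(\tau_j)$ as a combination of $Z(0)$ and the innovations $Z(\tau_j)-E_jZ(\tau_{j-1})$, and insert (2.4). Starting from the last kick, condition successively on the past and replace each $e^{iU_r(H_r)}$ by $e^{-s_r^2/2}$. By Cauchy–Schwarz and Proposition 2.4, the total error is
$$\lesssim\|F\|_{L^2}\big(\varepsilon^a+L^2\varepsilon^{9/100}\big)\lesssim\|F\|_{L^2}\,\varepsilon^a .$$
The innovations of $Y$ are Gaussian, and are independent of each other and of $X(0)$. This proves (1.2). ∎

## 3. Proof of Proposition 2.3

In this section $P$ denotes any quantity bounded by $\varepsilon^{-C}$, where $C$ depends on $d$ and $A_1$ but not on $A_2$. A configuration of $n$ particles is written $(\mathbf x,\mathbf v)$, with $\mathbf v\in\mathbb R^{dn}$.

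**Proof part 1: regular trajectories.** Choose $V=P$ so that $n\le V$ and $|\mathbf v|\le V$ outside an event of probability $\varepsilon^{2A_1}$, and discard that event. The **gap** of a pair is $g=|x_i-x_j|-\varepsilon$. Call a trajectory **$\eta$-regular** if:

1. at no time do two pairs have $g\le\eta$, and at grid times no pair does;
2. $g\le\eta$ implies $|\dot g|\ge\eta$.

We claim that $X$ fails to be $\eta$-regular with probability at most $P\eta$. Recall that the correlation functions of the Gibbs measure are bounded by those of the Poisson process. This settles the condition at grid times.

If two pairs have $g\le\eta$, they keep $g\le3\eta$ for a time $\eta/V$. At a fixed time the latter event has probability at most $P\eta^2$. By stationarity and Fubini, condition 1 fails with probability at most $P\eta$.

Now suppose condition 1 holds at level $3\eta$ on $[0,T+1]$, and condition 2 fails at some time. During the next $\eta/V$ units of time, the pair hits no third particle. Since $|\ddot g|\le4V^2/\varepsilon$ and a collision preserves $|\dot g|$, the pair keeps $g\le3\eta$ and $|\dot g|\le P\eta$. At a fixed time this again has probability at most $P\eta^2$. The claim follows.

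Fix $\eta=1/P$ so that the failure probability is at most $\varepsilon^{2A_1}$. On a regular trajectory, each maximal interval on which a pair has $g\le\eta$ contains exactly one collision and has length at least $\eta/V$. Hence there are at most $P$ collisions.

**Proof part 2: the linearized flow.** Fix the initial velocities and the kicks $(\xi_r)$. For $\vartheta\in[0,1]$, consider the trajectory with initial positions $\mathbf x$ and kicks $\vartheta\xi_r$. Suppose it is $\eta/2$-regular, with condition 1 holding on both sides of each kick. Then its collision times, collision points and velocities are smooth near $(\mathbf x,\vartheta)$.

Vary $\vartheta$ at unit speed and $\mathbf x$ with velocity $\mathbf y$. Let $(\mathbf q,\mathbf p)$ be the resulting variation of positions and velocities at a fixed time. In free flight $\dot{\mathbf q}=\mathbf p$ and $\dot{\mathbf p}=0$. At a kick, $\mathbf q$ increases by $\xi_r$.

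At a collision, let $\mathbf n$ be the unit normal of the obstacle $\{|x_i-x_j|<\varepsilon\}$ and $R=\mathrm{Id}-2\mathbf n\mathbf n^T$. Differentiating the reflection law gives
$$(\mathbf q,\mathbf p)\mapsto\big(R\mathbf q,\ R(\mathbf p+\mathsf K\mathbf q)\big),\qquad \mathsf K=2|\mathbf v\cdot\mathbf n|\,\Gamma^T\mathsf S\,\Gamma .$$
Here $\Gamma$ is the projection onto $\mathbf n^\perp$ along the incoming velocity $\mathbf v$, and $\mathsf S$ is the shape operator of the obstacle. The obstacle is convex, so $0\le\mathsf K\le P$.

Write $\mathbf p=\mathsf B\mathbf q+\mathbf f$, where $\mathsf B(0)=0$, $\mathbf f(0)=0$, and:

- in free flight, $\dot{\mathsf B}=-\mathsf B^2$ and $\dot{\mathbf f}=-\mathsf B\mathbf f$;
- at a collision, $\mathsf B\mapsto R(\mathsf B+\mathsf K)R$ and $\mathbf f\mapsto R\mathbf f$;
- at a kick, $\mathbf f\mapsto\mathbf f-\mathsf B\xi_r$.

Thus $\mathsf B$ is symmetric, $0\le\mathsf B\le P$, and $|\mathbf f|\le P\sigma$. The map from initial to final positions has Jacobian
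$$\mathcal J=\prod_j\det(\mathrm{Id}+t_j\mathsf B_j)\ge1,$$
where $t_j$ is the length of the $j$-th free flight and $\mathsf B_j$ is the value of $\mathsf B$ at its start. So there is a unique $\mathbf y=\mathbf y(\mathbf x,\vartheta)$ for which $\mathbf q(T)=0$.

Since $\mathsf B\ge0$, we have $\frac d{dt}|\mathbf q|\ge-|\mathbf f|$ in free flight. Integrating backward from $T$ gives, for this choice of $\mathbf y$,
$$|\mathbf q(t)|+|\mathbf p(t)|\le P\sigma\qquad(0\le t\le T). \tag{3.1}$$

**Proof part 3: the shadowing map.** Start from an $\eta$-regular trajectory at $\vartheta=0$ and solve $d\mathbf x/d\vartheta=\mathbf y(\mathbf x,\vartheta)$. By (3.1) and condition 2, all collision times, collision points and velocities move at speed at most $P\sigma$. For large $A_2$ the trajectory therefore stays $3\eta/4$-regular, and the solution exists up to $\vartheta=1$. There it is a trajectory of the kicked dynamics, within $P\sigma$ of the original one at all grid times.

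The map $\Psi:\mathbf x|_{\vartheta=0}\mapsto\mathbf x|_{\vartheta=1}$ is injective, by uniqueness for the differential equation. The final positions do not depend on $\vartheta$, so the Jacobian of $\Psi$ is $\mathcal J|_{\vartheta=0}/\mathcal J|_{\vartheta=1}$.

The derivative of $\mathsf B\mapsto\mathsf B(\mathrm{Id}+t\mathsf B)^{-1}$ is $\mathsf H\mapsto(\mathrm{Id}+t\mathsf B)^{-1}\mathsf H(\mathrm{Id}+t\mathsf B)^{-1}$, which has norm at most one. Hence the variations of the $t_j$, $R$ and $\mathsf K$ contribute additively to the variation of $\mathsf B_j$. This gives $|d\mathsf B_j/d\vartheta|\le P\sigma$, and then $|d\log\mathcal J/d\vartheta|\le P\sigma$.

The Gibbs density is constant in the positions on the allowed set. So, for every choice of kicks, $\Psi$ maps the Gibbs measure restricted to regular data to a measure bounded by $1+P\sigma$ times the Gibbs measure. For large $A_2$ this gives the coupling. ∎

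## 4. Equilibrium estimates and proof of Proposition 2.4

For a kernel $\varphi$ of order $n$ and a particle $w$, put
$$\Lambda_w(X)=\sum_{S\subset X,\ |S|<n}\frac{\mu^{j}}{j!}\int|\varphi(w,S,Z)|\,\mathfrak m^{\otimes j}(dZ),\qquad j=n-1-|S| .$$
This function increases with $X$, and it bounds the increment
$$I_n(\varphi)(X\cup w)-I_n(\varphi)(X)=I_{n-1}(\varphi(w,\cdot))(X).$$
For $w\in X$ we write $\Lambda_w$ for $\Lambda_w(X\setminus w)$.

**Lemma 4.1.** *Let $\varphi$ be $b$-tame and $q\in\{1,\dots,8\}$. Under the Gibbs measure and under the Poisson measure,*
$$\mathbb E\sum_{w\in X}\Lambda_w^q\le\mu\int\mathbb E\,\Lambda_w(X)^q\,\mathfrak m(dw)\le NC^nb^q . \tag{4.1}$$
*Under the Gibbs measure,*
$$\operatorname{Var}I_n(\varphi)\le N\big(4n\|\varphi\|_n^2+C^nb^2\varepsilon^{1/4}\big). \tag{4.2}$$
*Estimate (4.1) also holds when particles carry independent marks, if (2.1) holds uniformly in the marks of $Y$ after averaging over the others.*

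*Proof.* The first inequality in (4.1) is the Mecke formula, with the exclusion condition dropped. By Lemma A.1 and monotonicity, it suffices to prove the second for the Poisson measure.

Let $X'$ be an independent Poisson process. Then $\Lambda_w(X)$ is the average over $X'$ of $\sum_S|\varphi(w,S)|$, where $S$ runs over the $(n-1)$-subsets of $X\cup X'$. Apply Jensen's inequality and expand the $q$-th power as a sum over $S_1,\dots,S_q$. Use the Mecke formula and (2.1) to integrate the points of $S_q$ that lie in no earlier set, then those of $S_{q-1}$, and so on. At each step there are at most $2^{qn}$ choices of shared points. The velocity weights are absorbed because $\langle v\rangle^8M\le Ce^{-|v|^2/4}$. This proves (4.1).

For (4.2), use Lemma A.1 to couple the Gibbs process $X$ with a Poisson process $X^+\supset X$. Put $H_w=I_{n-1}(\varphi(w,\cdot))$ and $D_w=|H_w(X^+)-H_w(X)|$. The Poincaré inequality and the Wiener–Itô isometry give
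$$\operatorname{Var}I_n(\varphi)\le2\mu\int\mathbb E|H_w(X)|^2\,d\mathfrak m\le4nN\|\varphi\|_n^2+4\mu\int\mathbb ED_w^2\,d\mathfrak m .$$
Every term of $D_w$ contains a point of $X^+\setminus X$, and $\mathbb E|X^+\setminus X|\le C\varepsilon N$. By Cauchy–Schwarz and (4.1),
$$\mu\int\mathbb ED_w\,d\mathfrak m\le n\,\mathbb E\sum_{y\in X^+\setminus X}\Lambda_y(X^+\setminus y)\le NC^nb\,\varepsilon^{1/2}.$$
Also $D_w\le\Lambda_w(X^+)$. Interpolation with (4.1) for $q=3$ proves (4.2). ∎

*Proof of Proposition 2.4.* We use Chatterjee's method [Cha08]. Write $X=\tilde X(r-)$, $\xi=\xi_r$ and $U=U_r(H)$. Let $\xi'$ be an independent copy of $\xi$, and order the particles by independent uniform labels.

Let $D_i$ be the decrease of $H(X+\xi)$ when $\xi_i$ is replaced by $\xi_i'$. Let $D_i'$ be the same quantity after all earlier particles have already received their kicks $\xi'$. Telescoping, and then exchanging $\xi_i$ with $\xi_i'$, gives
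$$\mathbb E[Uf(U)\mid X]=\tfrac12\sum_i\mathbb E\big[D_i'\,(f(U)-f(U-D_i))\,\big|\,X\big].$$
Put $\mathcal T=\frac12\sum_iD_iD_i'$. The choice $f(U)=U$ gives $\mathbb E\mathcal T=s^2$. The choice $f(U)=e^{i\vartheta U}$ gives a differential equation in $\vartheta$ for the conditional characteristic function. Integrating it over $[0,1]$ yields
$$\big|\mathbb E[e^{iU}\mid X]-e^{-s^2/2}\big|\le\mathbb E\Big[|\mathcal T-s^2|+\sum_iD_i^2|D_i'|\ \Big|\ X\Big]. \tag{4.3}$$

Regard $\xi_i$, $\xi_i'$ and the label as a mark. Sum $|\varphi_n|$ over the $2^n$ ways of displacing each argument by $\xi$ or by $\xi'$. The result is a $2^nb$-tame marked kernel. Let $\Lambda_i$ be the sum over $n$ of the associated quantities. Then $|D_i|,|D_i'|\le N^{-1/2}\Lambda_i$.

Put $\bar n=c_0\ell$. Each term involves at most $\bar n$ particles, so removing particle $j$ changes $\mathcal T$ by at most $2\bar nN^{-1}\Lambda_j\max_i\Lambda_i$. Apply Lemma A.1 to the marked gas, then Hölder's inequality and (4.1):
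$$\operatorname{Var}\mathcal T\le C\bar n^2N^{-2}\,\mathbb E\Big[|X|^{3/4}\Big(\sum_i\Lambda_i^8\Big)^{1/2}\Big]\le C^{\bar n}b^4N^{-3/4}.$$
So the expectation of (4.3) is at most $C^{\bar n}(b^2N^{-3/8}+b^3N^{-1/2})$. Since $N\ge1/\varepsilon$, this is at most $b^2\varepsilon^{1/4}$ when $c_0$ is small. The left side of (4.3) is at most $2$, and the $L^2$ bound follows. ∎

## 5. Collision histories

Fix $J=[s_0,s_1]$ and $h$ as in Proposition 2.5. Put $n_1=\lfloor c_1\ell\rfloor$ and $n_2=2n_1$, where $c_1\le c_0/2$ is chosen in Section 6. Let $s_*$ be the last grid time not exceeding $s_0-\ell^2$, or $0$ if there is none. Throughout, $n\le n_2$ and $s_*\le t<s_1$.

### 5.1. The kernels

**Definition 5.1 (Histories).** Take $n\ge2$ particles at time $t$. Give each a **mark**, namely its own independent sequence of kicks. Let them move freely forward and receive their kicks at grid times after $t$. Overlaps are allowed and no kick is cancelled. A **contact** occurs when two approaching particles are at distance $\varepsilon$.

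At the first contact, if more than two particles are present, replace the pair by one **survivor**, which keeps its own position and mark. There are four choices. Two are the post-collisional states; these are **gain mergers** and have sign $+$. Two are the pre-collisional states; these are **loss mergers** and have sign $-$. Continue in the same way.

A sequence of choices is a **history**. It is **complete** if it leads to two particles whose first contact occurs at a time in $J$. Its **weight** is
$$(\text{product of the signs})\cdot e^{-\int\nu}\cdot\Delta h .$$
Here $\Delta h$ is evaluated at the final contact, and $\int\nu$ is the integral, up to that contact, of the sum of $\nu$ over the particles present. Histories with simultaneous contacts get weight zero. A history is **admissible** if fewer than $n_1$ particles are present at each grid time in $(t,s_0]$.

Let $g_n(t,Z)$ be the sum of the weights of the complete admissible histories starting from $Z$, averaged over the marks. Put $g_1=h$ on $J$ and $g_1=0$ elsewhere. Let $\Pi$ be the operator that averages over independent kicks of all arguments. The definition gives the following properties for $n\ge2$.

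- **(H1)** Along free motion, away from contacts and grid times, $\frac d{dt}g_n=\sum_i\nu(v_i)\,g_n$.
- **(H2)** Just before a contact, $g_n=\Delta g_{n-1}$, where $\Delta$ acts on the pair in contact.
- **(H3)** At a grid time $r\in(s_*,s_0]$, $g_n(r-)=\mathbb 1_{n<n_1}\Pi g_n(r)$. Also $g_n(s_1-)=0$.
- **(H4)** $|g_n|\le4^n$, and translating all particles by $y$ multiplies $g_n$ by $e^{ik\cdot y}$.

By (H4) and translation invariance, all sums built from these kernels have mean zero.

For $\beta\in\{1,2\}$ we define a **backward process**, with law $\mathbb P_\beta$. It starts at a uniform time in $J$ from a pair in contact. The position is uniform, and $(v,v_*,\omega)$ has density proportional to $((v-v_*)\cdot\omega)_+M(v)M(v_*)$. Particles move freely backward and undo their kicks.

Each particle $(x,v)$ branches at rate $\beta\nu(v)$. It receives a partner at $x+\varepsilon\omega$ with a fresh mark, where $(v_*,\omega)$ has density proportional to $|(v-v_*)\cdot\omega|M(v_*)$. If $(v-v_*)\cdot\omega<0$, both velocities are replaced by $v',v_*'$. This is a gain branching, and it has probability $1/2$. Otherwise the velocities are unchanged, and it is a loss branching.

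**Lemma 5.2.** *For every nonnegative function $f$ of histories starting at time $t$,*
$$\frac{\mu^n}{n!\,N}\int\mathbb E_{\rm marks}\sum_{\rm complete}e^{-\beta\int\nu}f\ d\mathfrak m^{\otimes n}\le C\Big(\frac2\beta\Big)^n\mathbb E_\beta\big[f;\ n\text{ particles at time }t\big].$$

*Proof.* Parametrize the relative position of the first pair in contact by the contact time and by $\omega$. The Jacobian is $\varepsilon^{d-1}|(v-v_*)\cdot\omega|$. There are $\binom n2$ pairs, and by symmetry the four survivors give twice one gain term and twice one loss term. Moreover,
$$2\binom n2\frac{\mu^n\varepsilon^{d-1}}{n!}=(n-1)\frac{\mu^{n-1}}{(n-1)!}.$$
Scattering preserves the collision measure, and kicks preserve $\mathfrak m$. So each of the $n-1$ remaining particles produces a gain branching at rate $\nu$ and a loss branching at rate $\nu$. Iterate this. The factor $e^{-\beta\int\nu}$ is the probability of no further branching. Dropping the condition that no other contact occurs gives the inequality. ∎

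**Lemma 5.3.** *The kernels $g_n$, $\Pi g_n$ and $\sum_iK_ig_n$ are $C^n$-tame. Here $K_i$ is $K$ acting on the $i$-th argument.*

*Proof.* Put $\tilde M=e^{-|v|^2/8}$. We claim that, for $|Y|=j\ge1$,
$$\frac{\mu^{n-j}}{(n-j)!}\int|g_n(t,Y,Z)|\,\tilde M^{\otimes(n-j)}\,dZ\le C^n . \tag{5.1}$$
Each particle in a history is the survivor of a set of initial particles. Call it **free** if that set does not meet $Y$. We drop all conditions forbidding additional contacts of free particles. This increases the integral, and different free particles then contribute independently.

Let $\mu\rho_i(t',v)\,dx\,dv$ be the density of free survivors of $i$ particles, counted with the absolute values of their weights. Then $\rho_1\le\tilde M$. For $i\ge2$, $\rho_i$ vanishes initially and
$$(\partial_{t'}+\nu)\rho_i\le\sum_{i'+i''=i}(Q^++Q^-)(\rho_{i'},\rho_{i''}),$$
where $Q^\pm$ are Boltzmann's gain and loss operators. Since $Q^\pm(\tilde M,\tilde M)\le C\nu\tilde M$, the Catalan recursion gives $\rho_i\le C^i\tilde M$.

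Now follow the particles that are not free. A merger between two of them occurs at a time determined by the past. A merger with a free survivor of $i$ particles occurs at rate at most $C^i\nu(v)$. Integrated against the damping $e^{-\int\nu}$, this contributes at most $C^i$. There are at most $C^n$ sequences of types, sizes and survivors. This proves (5.1).

The statements for $g_n$ and $\Pi g_n$ follow. For $K_i$, if the $i$-th argument lies in $Y$, we lose a factor $C\langle v_i\rangle$. If it is integrated, we use the invariance of the collision measure and $\langle v\rangle e^{-|v|^2/4}\le C\tilde M$. ∎

### 5.2. Geometric estimates

Put $V=\ell^2$. Given the past, each new velocity $v_*$ satisfies $\mathbb Ee^{|v_*|^2/4}\le C$, and it increases $\sum|v|^2$ by $|v_*|^2$. Hence the event $\sum|v|^2>V^2$ is negligible, even with polynomial velocity weights, and we discard it. The total branching rate is then at most $C\ell^3$. The total kick received by a particle is less than $\varepsilon$. Put
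$$\rho=\varepsilon^{1/(4d)},\qquad\eta=\varepsilon^{1/20}.$$
We use two elementary facts.

**(F1)** Condition on the backward process up to a branching. Then each of $v_*$, $v'$, $v_*'$, $v-v_*$ and $v'-v_*'$ lies in a given set of measure $m$ with probability $\lesssim m^{1/d}$.

Indeed, the law of $(v_*-v,\omega)$ is $\lesssim$ the uniform measure on a ball times the sphere. Under that measure, $v'-v$ and $v_*'-v$ are rotation invariant and their lengths have densities $\lesssim1$. So their densities are $\lesssim|w|^{1-d}$. The other three densities are $\lesssim1$.

**(F2)** Let $y(s)$, $0\le s\le2\ell^2$, be a path of speed at most $V$, apart from jumps of total size at most $\varepsilon$. If $|x-y(0)|\ge\rho/2$, the set of $|w|\le2V$ such that $|x+sw-y(s)|\le4\varepsilon$ for some $s$ has measure $\lesssim\varepsilon^{1/2}$.

Indeed, such a time satisfies $s\ge\rho/(8V)$. Sample these times at spacing $\varepsilon$. Each sample contributes $\lesssim(\varepsilon/\rho)^d$, periodic images included, and $\varepsilon^{d-1}\rho^{-d}\le\varepsilon^{3/4}$.

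Let $u_j$ and $u_j'$ be the pre- and post-collisional relative velocities at the $j$-th contact of a complete history, and let $\omega_j$ be its direction. Let $\mathbf e$ be the first coordinate vector. The history is **nondegenerate** if its contact times are $\eta$-separated and
$$|u_j\cdot\omega_j|\ge\eta,\qquad\operatorname{dist}(u_j,\mathbb R\mathbf e)\ge\eta,\qquad|u_j'\cdot u_l|\ge\eta\quad(j<l). \tag{5.2}$$
It is **ambiguous** if the same marked initial particles have another complete history.

**Lemma 5.4.** *There is $c\in(0,1/4]$ such that the following holds for the backward process, run while it has at most $n$ particles. Each event below has probability $\lesssim4^n\varepsilon^c$.*

1. *Two particles are within $\rho$ at a given time, or some particle is within $\rho$ of another at the moment it branches.*
2. *Two particles are at distance $\varepsilon$ other than at their common branching.*
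3. *The resulting history is ambiguous.*
4. *The resulting history is degenerate.*

*Proof.* We count the initial contact as a branching.

(1) With probability $1-O(\ell^C\sqrt\rho)$, no branching occurs within $\sqrt\rho$ of the given time. For two particles, consider the last branching that set one of their velocities, and extend their motion freely from there. To be within $\rho$, their relative velocity must lie in a set of measure $\lesssim\rho^{d/2}$. Apply (F1) and sum over pairs and branchings. The second statement follows by integrating in time, since the branching rate is $\lesssim1$.

(2) By (1), a newly set velocity starts at distance at least $\rho/2$ from the particles not involved in the branching. For these, use (F1) and (F2).

It remains to treat the two particles of one branching. Except with probability $\lesssim\varepsilon^c$, their relative speed is at least $\rho$ and no grid time lies within $\rho$ of the branching. They then separate by $\rho^2\gg\varepsilon$ before any kick. They can meet again only around the torus, after a time at least $1/(4V)$. The sampling argument of (F2) applies to their relative velocity.

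(3) Consider the first merger at which the two histories differ. In the second history the survivor has one of the velocities $v_*,v',v_*'$ of the corresponding branching. It must later meet one of the other particles. Until then, those particles follow one of at most $4^n$ evolutions, all determined before $(v_*,\omega)$ is drawn. Apply (1), (F2) and (F1).

(4) The conditions on the times and on $u_j\cdot\omega_j$ fail with probability $\lesssim\eta$. The second condition in (5.2) follows from (F1). For the third, $u_l$ is drawn before $u_j'$, and by (F1) we may assume $|u_l|\ge\sqrt\eta$. Then $u_j'$ must avoid a slab of width $2\sqrt\eta$, and (F1) applies again. ∎

### 5.3. Norms of the kernels

**Lemma 5.5.** *For $2\le n\le n_2$,*
$$\|g_n(t)\|_n^2\lesssim\|\Delta h\|^2+C^n\varepsilon^c,\qquad\|K_ig_n(t)\|_n^2\lesssim C^n\varepsilon^c, \tag{5.3}$$
$$\|\Pi g_n(t)\|_n^2\lesssim e^{-c_*n}+C_*^n\varepsilon^c . \tag{5.4}$$

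*Proof.* By Jensen's inequality we may fix the marks and average over them at the end. There are at most $4^n$ histories. So, by Cauchy–Schwarz and Lemma 5.2 with $\beta=2$, any class of histories contributes a squared norm at most $C^n$ times its probability. For a class of unambiguous histories, the factor $C^n$ is replaced by $C$.

**Proof of (5.3).** The first bound follows from this remark and Lemma 5.4(3), keeping the factor $|\Delta h|^2$ in Lemma 5.2.

For the second, $K_ig_n$ is a sum of three integrals over $(v_*,\omega)$. By Cauchy–Schwarz, the square of each is at most the corresponding integral of $|g_n|^2$, times the measure of those $(v_*,\omega)$ for which a complete history exists. If $x_i$ is at distance at least $\rho/2$ from the other particles, this measure is $\lesssim4^n\varepsilon^c$, as in the proof of Lemma 5.4(3). Otherwise it is at most $\nu(v_i)$. Integrate, use the invariance of the collision measure, and apply Lemma 5.4(1) in the second case.

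**Proof of (5.4), shallow histories.** The **lineage** of an initial particle follows it forward in time. At a gain merger in which it takes part, the lineage passes to the survivor. At a loss merger in which it takes part, the lineage ends unless it is the survivor.

Put $D=\lceil2A_2\rceil+4$. Call a history **deep** if some lineage passes through $D$ gain mergers, and **shallow** otherwise. The operator $\Pi$ is a contraction. By Lemma 5.4, it remains to treat the unambiguous shallow histories and the nondegenerate deep ones. For the former we show
$$\mathbb P_2(n\text{ particles at time }t,\ \text{shallow})\le Ce^{-c_*n}. \tag{5.5}$$

By the exponential moment bound on $v_*$, there is $C_0$ such that $\sum|v|^2\le C_0n$ as long as there are at most $n$ particles, except with probability $e^{-n}$. The total branching rate is then at most $C_1n$. Put $t_0=1/(10C_1)$. By a Poisson tail bound, outside an event of probability $Ce^{-cn}$, at least $n/2$ particles are already present at time $t+t_0$.

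These particles evolve independently and branch at rates bounded below. So each of them has probability at least some $p_D>0$ of producing $D$ successive gain branchings, along one line of descent, within time $t_0$. Any such line extends back to the lineage of an initial particle. The probability that none occurs is at most $(1-p_D)^{n/2}$. This proves (5.5).

**Proof of (5.4), deep histories.** Let $\varphi_i$ be the sum of the absolute weights of the nondegenerate histories in which the lineage of particle $i$ passes through $D$ gain mergers. Then the mean of $\|\varphi_i\|_n^2$ over the marks is at most $C^n$. Fix all variables except the first coordinate $x$ of $x_i$. We claim that, in any interval of length $2\sigma$,
$$\big|\{x:\varphi_i\ne0\}\big|\lesssim C_*^n\varepsilon^{D/2}. \tag{5.6}$$

Number the first $D$ gain mergers of the lineage $1,\dots,D$, with times $t_j$. Its partner at each of them is the survivor of a history of a subset of the other particles. So there are at most $8^n$ possible partner trajectories, and they do not depend on $x$. Fix the partners, the survivors, the periodic images, and the grid intervals containing the $t_j$. This is one of $\lesssim C_*^n$ choices.

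Each $t_j$ now solves a quadratic equation. Hence $\omega_D$ is a bounded semialgebraic function of $x$, with complexity bounded in terms of $d$ and $D$. Its components have boundedly many intervals of monotonicity, so $\int|\partial_x\omega_D|\,dx\le C_*$. Thus (5.6) follows if we show that $|\partial_x\omega_D|\ge\varepsilon^{-D/2}$ on nondegenerate histories.

Let $y_j$ be the $x$-derivative of the incoming position of the lineage, at the frozen time $t_j$. Let $w_j$ be the $x$-derivative of its incoming velocity. We prove by induction that
$$\operatorname{dist}(y_j,\mathbb Ru_j)\ge\frac{\eta}{8V^2}|y_j|,\qquad|w_j|\le\frac2\eta|y_j| . \tag{5.7}$$
For $j=1$ we have $y_1=\mathbf e$ and $w_1=0$, so (5.7) follows from (5.2).

Differentiating the contact condition gives $y_j+u_j\,\partial_xt_j=-\varepsilon\,\partial_x\omega_j$. Hence
$$|\partial_xt_j|\le|y_j|/\eta,\qquad|\partial_x\omega_j|\gtrsim\eta|y_j|/\varepsilon .$$
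Differentiating the scattering law gives
$$w_{j+1}=\pm\chi_j+O(|w_j|),\qquad\chi_j=(u_j\cdot\partial_x\omega_j)\omega_j+(u_j\cdot\omega_j)\partial_x\omega_j .$$
The vector $\chi_j$ is orthogonal to $u_j'$, and $|\chi_j|\ge\eta|\partial_x\omega_j|$. Finally,
$$y_{j+1}=(t_{j+1}-t_j)w_{j+1}+O(V|y_j|/\eta).$$
So $y_{j+1}$ is a vector orthogonal to $u_j'$, of length $\gtrsim\eta^3|y_j|/\varepsilon$, plus an error $\lesssim|y_j|/\eta$. The relative error is $\lesssim\varepsilon/\eta^4\ll\eta/V^2$. Since $|u_j'\cdot u_{j+1}|\ge\eta$, this proves (5.7) for $j+1$.

It also shows that $|y_{j+1}|\ge\varepsilon^{-1/2}|y_j|$ and $|\partial_x\omega_j|\ge\varepsilon^{-1/2}|y_j|$. This proves (5.6).

Now $\Pi$ is a product of commuting contractions, one of which averages in $x$ over an interval of length $2\sigma$. By Cauchy–Schwarz and (5.6),
$$\|\Pi\varphi_i\|_n^2\lesssim C_*^n\,\varepsilon^{D/2}\sigma^{-1}\|\varphi_i\|_n^2\le C_*^n\varepsilon^2\|\varphi_i\|_n^2 .$$
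Summing over $i$ and averaging over the marks completes the proof. ∎

## 6. Proof of Proposition 2.5

Put $G_t=\sum_{n=2}^{n_2}I_n(g_n(t))$ for $s_*\le t<s_1$, and $G_t=0$ otherwise. Put $\mathcal G_t=G_t+I_1(g_1(t))$.

**Proof part 1: an exact identity.** On a grid interval $[r,r')\subset[s_*,s_1)$, along the hard sphere flow, define $\mathcal R$ by
$$\mathcal G_{r'-}(X(r'))-\mathcal G_r(X(r))=\int_r^{r'}\Big[I_1(\mathcal Dg_1)+\sum_{n=2}^{n_2-1}I_n\Big(\sum_iK_ig_n\Big)\Big](X(t))\,dt+\mathcal R . \tag{6.1}$$
We now identify $\mathcal R$. In Definition 2.2, call the particles of $S$ **real** and the integrated ones **ghosts**. Free motion preserves $\mathfrak m$, so we may let the ghosts move freely. For $n\ge2$, the quantity $g_n(t,S(t),Z(t))$ changes in three ways.

(a) It changes continuously as in (H1). This contributes $I_n(\sum_i\nu(v_i)g_n)$.

(b) It jumps when a particle of $S$ collides with a real particle outside $S$. A collision of a pair $e$ contributes $I_{n-1}(\Delta_eg_n)(X\setminus e)$. The same holds for $n=1$.

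(c) It jumps at a contact between two of its arguments. By (H2), the jump is $-\Delta g_{n-1}$ plus the value of $g_n$ just after the contact.

Consider the terms $-\Delta g_{n-1}$ in (c). If both particles are real, they cancel (b) at order $n-1$. If both are ghosts, they vanish because $\int\mathcal L^\varepsilon g\,d\mathfrak m=0$. If exactly one is a ghost, its factor $-\mu$ combines with the flux $\varepsilon^{d-1}((v-v_*)\cdot\omega)_+$ and gives
$$\sum_{z\in X}I_{n-2}\big((\mathcal L^\varepsilon g_{n-1})(z,\cdot)\big)(X\setminus z)=I_{n-1}\Big(\sum_i\mathcal L_i^\varepsilon g_{n-1}\Big).$$
Since $\mathcal L^\varepsilon=-\nu+K$, these terms and (a) produce the integral in (6.1). So $\mathcal R$ consists of:

- the values of $g_n$ just after the contacts in (c);
- the terms (a) and (b) at the top order $n_2$.

**Proof part 2: the mass of the remainder.** For a real particle $i$, let $a_i$ be the sum of the absolute values of the terms of $\mathcal R$ that involve $i$. We claim that
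$$\mathbb E\sum_ia_i\lesssim NC^{n_2}\varepsilon^c . \tag{6.2}$$

Use stationarity and the Poisson bound on the correlation functions. Terms of the first kind are then bounded by $C^n$ times the flux of $|g_n|$, for the measure $\mu^n\mathfrak m^{\otimes n}/n!$, through the surfaces $|x_i-x_j|=\varepsilon$. In the variables of Lemma 5.2 with $\beta=1$, this flux counts the times at which two particles of the backward process are at distance $\varepsilon$, other than at their branching. There are $\lesssim1$ such times, and Lemma 5.4(2) applies.

Terms of the second kind are bounded by $C^{n_2}$ times the integral of $\sum_i\nu(v_i)|g_{n_2}|$. An admissible history of order $n_2$ has at least $n_1-1$ mergers before the next grid time. This has probability at most $(C\ell^3\delta)^{n_1-1}$, which is negligible. This proves (6.2).

**Proof part 3: the variance of the remainder.** Following Sinai [Sin74], we split the gas into **clusters**, the connected components of the collision graph on $[r,r')$. Let $\lambda_j$ be the measure $\mu^j\mathfrak m^{\otimes j}/j!$, restricted to sets of $j$ particles with speeds at most $\ell$ that form one cluster under their own dynamics.

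Order in time the $j-1$ collisions that join different components. At each of them, integrate the relative translation of the two components. By conservation of energy, $\sum_{i,i'}|v_i-v_{i'}|\le2j^2\ell$. So the total mass of $\lambda_j$ is at most
$$\frac{L^d\mu^j}{j!}\cdot\frac{(C\varepsilon^{d-1}j^2\ell\delta)^{j-1}}{(j-1)!}\le N(C\ell\delta)^{j-1}. \tag{6.3}$$

Let $\Omega$ be the event that all speeds at time $r$ are at most $\ell$ and all clusters have at most $\ell^2$ particles. By (6.3), its complement is negligible. By (6.1), Lemma 5.3 and (4.1), $\|\mathcal R\|_{L^4}$ is polynomially bounded. So we may condition on $\Omega$.

Given $\Omega$, the clusters form a hard-core gas as in Lemma A.1, with intensity $\sum_{j\le\ell^2}\lambda_j$. Two clusters are incompatible when their trajectories come within $\varepsilon$. Speeds are now at most $\ell^2$. By (6.3) and translation invariance, the intensity of the clusters incompatible with a given one is at most
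$$\sum_j\mu(C\ell\delta)^{j-1}\cdot\ell^2j\cdot C\varepsilon^{d-1}(\ell^2\delta+\varepsilon)\le C\ell^4\delta\le\tfrac12 .$$

Removing a whole cluster $\mathcal C$ leaves all other trajectories unchanged. The resulting change of $\mathcal R$ has two bounds. By part 1 it is at most $\sum_{i\in\mathcal C}a_i$. By (6.1) it is at most $\sum_{i\in\mathcal C}\Lambda_i^*$, where $\Lambda_i^*$ adds up the quantities $\Lambda_i$ of the kernels in (6.1), at the two endpoints and integrated in time. By stationarity, Lemma 5.3 and (4.1), $\mathbb E\sum_i(\Lambda_i^*)^3\le NC^{n_2}$.

The remainder has mean zero, also given $\Omega$, by (H4). Lemma A.1, Cauchy–Schwarz and (6.2) now give, up to a negligible term,
$$\mathbb E|\mathcal R|^2\lesssim\Big(\mathbb E\sum_ia_i\Big)^{1/2}\Big(\mathbb E\sum_i(\Lambda_i^*)^3\Big)^{1/2}\lesssim NC^{n_2}\varepsilon^{c/2}. \tag{6.4}$$

**Proof part 4: the kicks.** Since $\mathfrak m$ is translation invariant, averaging $I_n(g)(X+\xi)$ over $\xi$ gives $I_n(\Pi g)(X)$. Let $r\in(s_*,s_0]$ be a grid time at which the kick is not cancelled. By (H3),
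$$G_r(\tilde X(r))-G_{r-}(\tilde X(r-))=U_r(G_r)+\sum_{n=n_1}^{n_2}I_n(\Pi g_n(r))(\tilde X(r-)). \tag{6.5}$$
By (4.2) and (5.4), the last sum has squared $L^2$ norm $\lesssim N(e^{-c_*n_1}+C_*^{n_2}\varepsilon^c)$.

If $s_*>0$, then at $r=s_*$ the sum in (6.5) also contains the orders $n<n_1$. Their norms $\|g_n(s_*)\|_n$ are negligible, since they require fewer than $n_1$ branchings during a time $\ell^2$. So the same bound holds.

A kick is cancelled with probability at most $CN^2\sigma$. Since $A_2\ge100d$, the $L^4$ bounds from (4.1) show that cancellations contribute $O(\varepsilon)$ in $L^2$.

Choose $c_1$ so small that every factor $C^{n_2}$ and $C_*^{n_2}$ above is at most $\varepsilon^{-\min(c/8,\,1/200)}$. Then choose
$$0<\gamma<\min\big(c/8,\ c_*c_1/2,\ 1/200\big).$$
Add (6.1) and (6.5) from time $s$ to time $s_1$. Only $\lesssim1$ grid intervals contribute. The terms containing $K_i$ are controlled by (4.2) and (5.3), and the remainders by (6.4). This proves (2.2). Estimate (2.3) follows from (4.2) and (5.3), and tameness from Lemma 5.3. ∎

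## Appendix A. Some auxiliary results

For particles in $\mathbb R^d$, the following Poincaré inequality is in [KL05]. We include a proof because we also apply it to clusters.

**Lemma A.1.** *Let $\lambda$ be a finite measure on a space with a symmetric incompatibility relation. Suppose that the elements incompatible with any given one have measure at most $1/2$. Let $X$ be the Poisson process of intensity $\lambda$, conditioned to contain no incompatible pair. Then*
$$\operatorname{Var}H\le2\,\mathbb E\sum_{w\in X}|H(X)-H(X\setminus w)|^2\le2\int\mathbb E|H(X\cup w)-H(X)|^2\,\lambda(dw).$$
*Moreover, $X$ can be realized as a subset of a Poisson process $X^+$ of intensity $\lambda$. For the Gibbs measure, $\mathbb E|X^+\setminus X|\le C\varepsilon N$.*

*Proof.* Propose new points with intensity $\lambda$, accept the compatible ones, and let each point die at rate one. This chain is reversible for the law of $X$. Its Dirichlet form is $\mathbb E\sum_w|H(X)-H(X\setminus w)|^2$.

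Couple two copies with the same proposals and the same death clocks. Each discrepancy dies at rate one and creates new ones at rate at most $1/2$. So for bounded $H$, the variance of the evolved function is $O(e^{-t})$. By the spectral theorem the gap is at least $1/2$, which is the first inequality.

The Mecke formula gives
$$\mathbb E\sum_{w\in X}f(w,X\setminus w)=\int\mathbb E\big[f(w,X)\mathbb 1_{w\text{ compatible with }X}\big]\lambda(dw), \tag{A.1}$$
and hence the second inequality. Accepting all proposals produces $X^+$. For the Gibbs measure, (A.1) gives $\mathbb E|X|\ge N(1-C\mu\varepsilon^d)=N(1-C\varepsilon)$. ∎

**Lemma A.2.** *Let $h=e^{ik\cdot x}u(v)$ and $h'=e^{ik'\cdot x}u'(v)$, with $k,k'\in\frac{2\pi}L\mathbb Z^d\setminus\{0\}$. Then, with norms in $L^2(M)$,*
$$N^{-1}\,\mathbb E\big[I_1(h)\overline{I_1(h')}\big]=\mathbb 1_{k=k'}\big(\langle u,u'\rangle+O(\varepsilon\|u\|\|u'\|)\big).$$

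*Proof.* For $k\ne k'$ use translation invariance. For $k=k'$, formula (A.1) shows that the expectation equals $\langle u,u'\rangle\,\mathbb E|X|+\mathbb E[H\,\overline{I_1(h')}]$, where
$$H=\mu\int h(w)\,\mathbb 1_{w\text{ compatible with }X}\,\mathfrak m(dw).$$
Adding a particle changes $H$ by $O(\varepsilon\|u\|)$. By Lemma A.1, $\operatorname{Var}H\le C\varepsilon^2N\|u\|^2$ and $\operatorname{Var}I_1(h')\le2N\|u'\|^2$. ∎

The last lemma is the classical Hilbert expansion; compare [EP75]. We use that $\mathcal L$ is self-adjoint and nonpositive, has a spectral gap, and has kernel spanned by $1,v,|v|^2$ [Gra63, BM05].

**Lemma A.3.** *For each mode and $|k|\le1$ there is a function $u(v)$ with*
$$|u-e_\alpha|\le C|k|e^{|v|^2/8},\qquad\big\|\big(ik\cdot v+\mathcal L-ic_\alpha|k|+\kappa_\alpha|k|^2\big)u\big\|_{L^2(M)}\le C|k|^3 .$$

*Proof.* Let $\mathcal P$ be the projection onto $\ker\mathcal L$, and put $\varpi=\hat p\cdot v-c_\alpha$ and $u_1=(-\mathcal L)^{-1}j_\alpha$.

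The kernel of $\mathcal P\varpi\mathcal P$ in $\ker\mathcal L$ is spanned by the modes $e_\beta$ with $c_\beta=c_\alpha$. For these modes, $\langle\varpi u_1,e_\beta\rangle=\langle u_1,j_\beta\rangle=\kappa_\alpha\mathbb 1_{\alpha=\beta}$, by reflection symmetry. Hence there is $e'\in\ker\mathcal L$ with $\mathcal P\varpi(u_1+e')=\kappa_\alpha e_\alpha$. Put
$$u_2=\mathcal L^{-1}\big(\varpi(u_1+e')-\kappa_\alpha e_\alpha\big),\qquad u=e_\alpha+i|k|(u_1+e')+|k|^2u_2 .$$
The terms of order $|k|$ and $|k|^2$ cancel.

It remains to check that $\mathcal L^{-1}$ preserves bounds by $W=e^{b|v|^2}$ for $0<b<1/4$. We apply this with $b=1/16$ for $u_1$ and $b=1/8$ for $u_2$. The operator $K_0=\mathcal L+\nu$ has a symmetric kernel. By conservation of energy and dominated convergence, $|K_0|W/(\nu W)\to0$ as $|v|\to\infty$. For bounded $v$ the kernel is uniformly integrable against $W$, as in (F1).

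So $K_0$ is a bounded, compactly supported kernel plus a symmetric remainder $K_1$ with $|K_1|W\le\frac12\nu W$. The operator $\nu^{-1}K_1$ has norm at most $1/2$ for the weighted supremum norm. By Schur's test it has norm at most $1/2$ on $L^2(\nu M)$ as well. A Neumann series gives the claim. ∎
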